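\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Is}{Is}
\DeclareMathOperator{\av}{av}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Envelopes of hyperbolic approximate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
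We prove a converse of the Milnor--Schwarz lemma for approximate groups in negative curvature. A finitely generated approximate group which is quasi-isometric to a non-elementary proper geodesic hyperbolic space is, up to a small kernel, a uniform approximate lattice in the isometry group of a rank one symmetric space or of a locally finite graph. The main step is to show that its left-regular quasi-action is uniform on the whole group which it generates.

We deduce that every symmetric space of non-compact type is QI-rigid with respect to approximate groups. This solves a problem of Bj\"orklund and Hartnick for these spaces. We also obtain a splitting theorem for ordinary groups: a finitely generated group which commensurates an undistorted non-elementary hyperbolic subgroup acts geometrically on a product.
\end{abstract}

\section{Introduction}

\subsection{A converse of the Milnor--Schwarz lemma}

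This article is concerned with the question whether an abstract approximate group can be recognized as an approximate lattice from its large-scale geometry.

We use the language of Bj\"orklund and Hartnick \cite{BH}. An \emph{approximate group} $(\Lambda,\Lambda^\infty)$ consists of a group $\Lambda^\infty$ and a symmetric generating subset $\Lambda\ni e$ such that finitely many translates of $\Lambda$ cover $\Lambda^2$. It is \emph{finitely generated} if $\Lambda^\infty$ is, and then $\Lambda$ is always equipped with the restriction of a word metric of $\Lambda^\infty$. A \emph{uniform approximate lattice} in a locally compact second countable (lcsc) group $G$ is a uniformly discrete and relatively dense approximate subgroup. A homomorphism $\varphi:\Lambda^\infty\to G$ is a \emph{geometric representation} if $\varphi(\Lambda)$ is a uniform approximate lattice and $\varphi$ has \emph{small kernel}. The latter means that $\Lambda\to\varphi(\Lambda)$ is a quasi-isometry with respect to word metrics of $\Lambda^\infty$ and $\varphi(\Lambda^\infty)$.

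If $G$ is compactly generated, then a geometric representation restricts to a quasi-isometry $\Lambda\to G$. This is the Milnor--Schwarz lemma of \cite[Thm.~3.4]{BH}. Every finitely generated group is a lattice in itself, but an approximate group comes with no comparable envelope: it need not even be given together with a geodesic space on which it acts geometrically by isometries. We construct an envelope for every member of the following class.

\begin{definition}\label{DefHyp}
A finitely generated approximate group $(\Lambda,\Lambda^\infty)$ is \emph{undistorted hyperbolic} if $\Lambda$ is quasi-isometric to a proper geodesic Gromov hyperbolic space with at least three boundary points.
\end{definition}

These are the non-elementary hyperbolic approximate groups of Cordes, Hartnick and Toni\'c \cite{CHT} which are undistorted in their sense, or equivalently quasi-convex in the sense of \cite{BH}.

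\begin{theorem}[Existence of envelopes, see Subsection \ref{SecEnvelopes}]\label{ThmEnvelope}
Every undistorted hyperbolic approximate group admits a geometric representation into $\Is(Y)$, where $Y$ is either a rank one symmetric space of non-compact type or a connected locally finite graph.
\end{theorem}

Thus a non-elementary hyperbolic approximate group in the sense of \cite{CHT} has a geometric representation into a compactly generated group if and only if it is quasi-convex. For this class, that is an answer to \cite[Problem~3]{BH}, which asks which approximate groups are quasi-convex. It also follows that an undistorted hyperbolic approximate group is quasi-isometric to a locally finite vertex-transitive graph. The analogous statement for nilpotent approximate groups is false \cite[Example~2.21]{BH}.

Theorem \ref{ThmEnvelope} rests on a statement about the \emph{left-regular quasi-action} \cite[Prop.~3.11]{BH}. Left multiplication by $\gamma\in\Lambda^k$, followed by a nearest point projection to $\Lambda$, is a quasi-isometry of $\Lambda$ whose constants may grow with $k$. The classical rigidity theorems, in contrast, concern \emph{quasi-actions of groups}. These are families of maps $x\mapsto\gamma\cdot x$ with common quasi-isometry constants, for which $e\cdot x$ and $\gamma\cdot(\gamma'\cdot x)$ are uniformly close to $x$ and $(\gamma\gamma')\cdot x$ respectively.

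\begin{theorem}[Uniformity, see Subsection \ref{SecUniform}]\label{ThmUniform}
Let $(\Lambda,\Lambda^\infty)$ be an undistorted hyperbolic approximate group. Then there is a quasi-action of the group $\Lambda^\infty$ on $\Lambda$ such that, for every $k\geq1$, the distance between $\gamma\cdot x$ and $\gamma x$ is bounded over all $\gamma\in\Lambda^k$ and $x\in\Lambda$.
\end{theorem}

Consequently every rigidity theorem for cobounded quasi-actions of groups on a non-elementary proper hyperbolic space applies to approximate groups. The absence of distortion is essential.

\begin{example}\label{ExFibre}
Let $\Lambda^\infty=\Sigma\rtimes\langle\tau\rangle$ be the fundamental group of a closed hyperbolic $3$-manifold which fibres over the circle, and let $\Lambda=\Sigma\cup\{\tau^{\pm1}\}$. This approximate group is coarsely equivalent to the hyperbolic plane. However, $\Sigma$ is exponentially distorted, and the powers of the pseudo-Anosov automorphism $\tau$ are not uniform quasi-isometries of $\Sigma$. The conclusions of both theorems fail.
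\end{example}

\subsection{QI-rigidity}

Following \cite{BH}, a compactly generated lcsc group $G$ is \emph{QI-rigid with respect to approximate groups} if every finitely generated approximate group quasi-isometric to $G$ has a geometric representation into $G$. Problem~2 of \cite{BH} asks for such groups. It is solved there for the isometry groups of spaces all of whose quasi-isometries are uniformly close to isometries, such as irreducible symmetric spaces of higher rank and quaternionic hyperbolic spaces. Real and complex hyperbolic spaces and trees have far more quasi-isometries than isometries, and to our knowledge the problem was open for all of them.

\begin{theorem}[QI-rigidity, see Subsection \ref{SecQI}]\label{ThmQI}
\leavevmode
\begin{enumerate}[(i)]
\item Let $Y$ be any symmetric space of non-compact type, with the metric given by the Killing form. Then $\Is(Y)$ is QI-rigid with respect to approximate groups.
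\item A finitely generated approximate group which is quasi-isometric to the $3$-regular tree has a geometric representation into the automorphism group of a locally finite tree.
\end{enumerate}
\end{theorem}

The approximate lattices which occur in (i) have been classified by Hrushovski \cite{Hru}: up to commensurability they are products of lattices and arithmetic model sets. An approximate group which has the large-scale geometry of $Y$ is therefore assembled from lattices and arithmetic data.

\subsection{Commensurated subgroups}

The union of a commensurated subgroup and a finite symmetric generating set of the ambient group is an approximate group. Our results therefore have a consequence for ordinary groups.

\begin{corollary}[Splitting, see Subsection \ref{SecComm}]\label{CorComm}
Let $\Gamma$ be a finitely generated group and let $\Sigma<\Gamma$ be a commensurated non-elementary hyperbolic subgroup. The following are equivalent.
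\begin{enumerate}[(i)]
\item $\Sigma$ is undistorted in $\Gamma$.
\item There is an isometric action of $\Gamma$ on a rank one symmetric space or a connected locally finite graph whose restriction to $\Sigma$ is proper and cocompact.
\end{enumerate}
In this case $\Gamma$ acts properly and cocompactly on the product of this space with the coset graph of $\Gamma/\Sigma$. In particular, $\Gamma$ is quasi-isometric to $\Sigma\times\Gamma/\Sigma$.
\end{corollary}

In the terminology of Margolis \cite{Mar2}, undistorted commensurated non-elementary hyperbolic subgroups are uniformly commensurated. A related result is due to Lazarovich, Krishna and Mj \cite{LKM}, who bound the \emph{average} distortion of the abstract commensurators of a geometrically rigid residually finite hyperbolic group. We assume neither rigidity nor residual finiteness of $\Sigma$, so that free groups and surface groups are allowed. The hypothesis is on the embedding of $\Sigma$ instead.

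\subsection{The method}

The translates $\gamma\Lambda$ are parallel hyperbolic spaces with a common boundary, and we call them \emph{leaves}. Theorem \ref{ThmUniform} says that all leaves induce uniformly equivalent structures on this boundary. Hrushovski's quasi-model theorem \cite{Hru} parametrizes the leaves by a locally compact group $H$, so that we can speak of a random leaf. The proof then has three steps.

First we construct Lipschitz retractions onto the leaves. Their equivariance is imperfect, because the quasi-model is only a homomorphism up to bounded errors. Averaging along the directions of these errors reduces the imperfection to a small fraction of the quantity which we want to bound. Secondly, since $\Lambda$ has no fixed point at infinity, retracting to a random leaf and back moves a given point very little. This bounds the quantity in question by a small multiple of itself plus a constant, and it shows that any given finite configuration looks the same in most leaves. Finally, a martingale argument on $H$ passes from most leaves to all leaves.

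Several ingredients are adapted from elsewhere. The retractions are weighted circumcentres, in the spirit of Lipschitz extension into injective hulls \cite{Lang} and of the Bochi-type inequality of Breuillard and Fujiwara \cite{BF}. The way in which we measure lengths is modelled on the $\ell^p$-cocycles of \cite{BP,Yu}. Lemma \ref{LemTransport} is a mass transport argument, cf.\ \cite{AL}, and the martingale plays the role of zooming in at a density point in the work of Tukia \cite{Tukia}. To pass from quasi-actions of groups to isometric actions we quote Margolis \cite{Mar1}, Kleiner--Leeb \cite{KL,KL2} and Mosher--Sageev--Whyte \cite{MSW}.

The leaves are introduced in Section \ref{SecLeaves}. The first two steps occupy Sections \ref{SecRetractions} and \ref{SecRandom}. Section \ref{SecFinal} contains the third step and the proofs of the results stated above.

\section{The leaves of an approximate group}\label{SecLeaves}

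\subsection{The action on the boundary}

Until the end of Subsection \ref{SecUniform} we fix an undistorted hyperbolic approximate group $(\Lambda,\Gamma)$ and a left-invariant word metric $d$ on $\Gamma$, and we put $|x|=d(e,x)$. The letter $C$ denotes constants which may change from line to line. They depend only on the data fixed once and for all, and on parameters shown as subscripts. We write $a\preceq b$ for $a\leq Cb+C$, and $a\asymp b$ if $a\preceq b\preceq a$.

Join two points of $\Lambda$ by an edge if their distance is at most a sufficiently large constant. This gives a connected locally finite hyperbolic graph $X$, whose path metric $d_X$ is bi-Lipschitz to $d|_\Lambda$. Let $Z=\partial X$. We write $(x|y)_z$ for the Gromov product in $X$, and $(x|y)=(x|y)_e$. We use the following standard facts \cite{BrH,GH}. Up to a bounded error, $(x|y)_z$ is the distance from $z$ to a geodesic $[x,y]$. Quasi-isometries with fixed constants preserve Gromov products up to $\asymp$. For some $\eps>0$ and every vertex $z$ there is a metric $\vartheta_z$ on $\Lambda\cup Z$ with
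\[
C^{-1}e^{-\eps(x|y)_z}\leq\vartheta_z(x,y)\leq Ce^{-\eps(x|y)_z}\qquad(x\neq y).
\]
We put $\vartheta=\vartheta_e$.

Let $\pi:\Gamma\to\Lambda$ be a nearest point projection. If $\gamma\in\Lambda^k$, then $\gamma\Lambda$ is at Hausdorff distance at most $C_k$ from $\Lambda$. Hence $x\mapsto\pi(\gamma x)$ is a quasi-isometry of $X$ whose constants depend only on $k$, and $\Gamma$ acts on $Z$ by homeomorphisms. Inside Gromov products we identify a point of $\Lambda^k$ with its image under $\pi$.

Fix a countable dense $\Gamma$-invariant subset $Z_0\subset Z$. Let $T$ be the set of triples of distinct points of $Z_0$, and fix $t_0\in T$. For $t\in T$ choose a vertex $c(t)\in\Lambda$ which is uniformly close to the three sides of the ideal triangle $t$. It is determined up to a bounded error, so that
\begin{equation}\label{EqCentre}
d(c(\gamma t),\gamma c(t))\leq C_k\qquad(\gamma\in\Lambda^k,\ t\in T).
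\end{equation}
In particular, every $x\in\Lambda$ is uniformly close to $c(xt_0)$. Moreover, $d(c(s),c(t))\leq C$ for all $s$ in some neighbourhood of $t$ in $Z^3$. Put
\[
\rho(t,t')=d_X(c(t),c(t')),\qquad (t_1|t_3)_{t_2}=(c(t_1)|c(t_3))_{c(t_2)}.
\]
Since $\rho(t,t')=(t|t)_{t'}$, every statement about Gromov products contains one about distances. Our goal is the following form of Theorem \ref{ThmUniform}.

\begin{theorem}\label{ThmMain}
We have $\rho(\gamma t,\gamma t')\preceq\rho(t,t')$ for all $\gamma\in\Gamma$ and $t,t'\in T$.
\end{theorem}

\subsection{Three geometric lemmas}

\begin{lemma}\label{LemTurn}
The boundary $Z$ is infinite, and $\Gamma$ fixes no point of it. There is a finite set $S_0\subset\Lambda$ such that for all $x,y\in\Lambda$ some $s\in S_0$ satisfies $(x|sy)\leq C$.
\end{lemma}

\begin{proof}
Let $\xi\in Z$. Every vertex is close to the centre of a triple. It is therefore the origin of two rays whose endpoints have bounded Gromov product, at this vertex, with each other and with $\xi$. Start at $e$, follow both rays for a long fixed time, and iterate. We obtain a quasi-isometrically embedded binary tree all of whose vertices $x$ satisfy $(x|\xi)\leq C$. In particular $Z$ is infinite, and the number of such $x$ with $|x|\leq n$ grows exponentially in $n$. If $\Gamma$ fixes $\xi$, then translation by $x^{-1}\in\Lambda$ gives $(e|\xi)_{x^{-1}}\leq C$. Thus $x^{-1}$ is close to the ray $[e,\xi)$, and since $|x^{-1}|=|x|$ there are only linearly many such $x$. This is a contradiction.

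If the last assertion fails, then there are $x_n,y_n\in\Lambda$ such that $(x_n|sy_n)\to\infty$ for every $s\in\Lambda$. Passing to a subsequence, we have $x_n\to\xi$ and $y_n\to\eta$ with $s\eta=\xi$ for all $s\in\Lambda$. Then $\xi=\eta$ is fixed by $\Gamma$, which is impossible.
\end{proof}

\begin{lemma}\label{LemSchottky}
For every $M\in\mathbb N$ there are $\lambda_1,\dots,\lambda_M\in\Lambda^3$ with the following property. For each $y\in\Lambda$ one can declare all but at most one of the indices $1,\dots,M$ \emph{admissible} for $y$, in such a way that $(\lambda_iy|\lambda_jy')\leq C_M$ whenever $i\neq j$ are admissible for $y$ and $y'$ respectively.
\end{lemma}

\begin{proof}
Let $\xi\in Z$ and let $x_n\to\xi$ in $\Lambda$. Choose $s_n\in S_0$ with $(x_n^{-1}|s_nx_n^{-1})\leq C$. Translating by $x_n$ and by $x_ns_n^{-1}$, we see that the geodesics from $e$ to $x_ns_n^{\pm1}x_n^{-1}$ pass close to $x_n$. Hence both $x_ns_nx_n^{-1}$ and its inverse converge to $\xi$.

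Applying this to $M$ distinct points of $Z$, we find a constant $D$ and arbitrarily long elements $\lambda_i\in\Lambda^3$ with $(\lambda_i|\lambda_j)\leq D$ and $(\lambda_i^{-1}|\lambda_j^{-1})\leq D$ for $i\neq j$. By hyperbolicity, $(y|\lambda_i^{-1})\leq D+C$ for all but at most one $i$, and we call these indices admissible. For them $(\lambda_iy|e)_{\lambda_i}\preceq D$. If the $\lambda_i$ are long enough, then $(\lambda_iy|\lambda_i)$ is much larger than $D$, and hyperbolicity gives $(\lambda_iy|\lambda_jy')\leq D+C$.
\end{proof}

We also need a Morse lemma in which the lower bound on distances is only required across one point.

\begin{lemma}\label{LemMorse}
Let $K,D\geq1$, and let $(\beta_i)$ be vertices of $X$ indexed by a finite or infinite interval of $\Z$ containing $0$. Assume that
\[
d_X(\beta_i,\beta_{i+1})\leq K+D\quad\text{for all }i,\qquad
d_X(\beta_i,\beta_j)\geq\frac{j-i}{K}-D\quad\text{for }i\leq0\leq j,
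\]
and that $d_X(\beta_0,\beta_j)\leq K|j|+D$ for all $j$. Then the sequence has endpoints $\beta_\pm\in\Lambda\cup Z$, and $(\beta_-|\beta_+)_{\beta_0}\leq C_KD$.
\end{lemma}

\begin{proof}
The products $(\beta_i|\beta_{i+1})_{\beta_0}$ grow linearly in $|i|$, so the endpoints exist. Let $1\leq n\leq(\beta_-|\beta_+)_{\beta_0}-C$ be an integer. There is a vertex $z$ at distance $n$ from $\beta_0$ which is close to both geodesics $[\beta_0,\beta_\pm]$. Put $b=\min_{i\geq0}d_X(z,\beta_i)\leq n$. Since $d_X(z,\beta_i)\geq\max\{b,\,i/K-D-n\}$ for $i\geq 0$, we have
\[
C^{-1}\leq\vartheta_z(\beta_0,\beta_+)\leq\sum_{i\geq0}\vartheta_z(\beta_i,\beta_{i+1})
\leq C_K\,e^{\eps D}(D+n)\,e^{-\eps b}.
\]
Hence $b\leq C_K(D+\log n)$, and the same holds for negative indices. We thus find $i\leq0\leq j$ such that $\beta_i$ and $\beta_j$ are both within $C_K(D+\log n)$ of $z$. The lower bound in the hypothesis gives $j\leq C_K(D+\log n)$. Therefore $n\leq d_X(\beta_0,\beta_j)+d_X(\beta_j,z)\leq C_K(D+\log n)$, which implies $n\leq C_KD$.
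\end{proof}

\subsection{The quasi-model}

The following theorem is due to Hrushovski \cite[\S\S4--5]{Hru}. We quote it in the form given by Machado \cite[\S2.3]{Mac}, which incorporates \cite[Lemma~2.8]{Mac2}. It holds for arbitrary approximate groups.

\begin{theorem}[Hrushovski]\label{ThmHru}
There are a subgroup $\Gamma_0<\Gamma$ of finite index, a locally compact group $H$, a closed normal subgroup $A\cong\R^n$ of $H$ with a conjugation-invariant Euclidean norm, a closed ball $E\subset A$ around the identity, and a map $f:\Gamma_0\to H$ with the following properties.
\begin{enumerate}[(i)]
\item $f(xy)\in f(x)f(y)E$ for all $x,y\in\Gamma_0$.
\item For every relatively compact identity neighbourhood $V\subset H$, the set $f^{-1}(VE)$ is commensurable with $\Lambda$.
\item $f(\Gamma_0)$ is relatively dense in $H$.
\end{enumerate}
\end{theorem}

For large $k$ the pair $(\Lambda^k\cap\Gamma_0,\Gamma_0)$ is again an undistorted hyperbolic approximate group, and Theorem \ref{ThmMain} for this pair implies it for $(\Lambda,\Gamma)$. We therefore assume that $\Gamma_0=\Gamma$. Then $f(\Lambda)$ is relatively compact, and the preimage of each compact set lies in a power of $\Lambda$. Since $\Gamma$ is finitely generated, $H$ is compactly generated. Dividing by a compact normal subgroup, we may assume that $H$ is second countable.

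Note that $E$ is symmetric and invariant under conjugation, so that error terms can be moved freely inside products. We have $f(e)\in E$ and $f(x^{-1})\in f(x)^{-1}E^2$.

Let $\nu$ be a left Haar measure on $H$. Fix a compact symmetric identity neighbourhood $W\supset E$ which generates $H$ and satisfies $H=f(\Gamma)W^\circ$. For $h\in H$ let $|h|$ be the word length with respect to $W$. For $N\geq1$ let $B_N\subset A$ be the Euclidean ball of radius $N$ around the identity, and let $\av_N\phi(a)$ be the average of a function $\phi$ over $a\in B_N$. Fix $C_*\geq1$ such that $|a|\leq C_*N$ for all $N\geq1$ and $a\in B_N$.

\begin{remark}
One cannot take $A$ to be trivial in general. For instance, let $\Gamma<\widetilde{\rm SL}_2(\R)$ be the preimage of a cocompact Fuchsian group, and let $\Lambda$ consist of the elements whose translation number is at most a large constant in absolute value. Then $\Lambda$ is undistorted hyperbolic, and $f$ is the translation number, with $H=A=\R$.
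\end{remark}

\subsection{Leaves}

Choose a Borel map $\sigma:H\to\Gamma$ with $h\in f(\sigma(h))W$ and $\sigma(e)=e$. The \emph{leaf} at $h$ is the translate $X_h=\sigma(h)X$ of the graph $X$, with vertex set $\Lambda_h=\sigma(h)\Lambda\subset\Gamma$. We identify $\partial X_h$ with $Z$ by declaring that $\sigma(h)x_n\to\sigma(h)\xi$ whenever $x_n\to\xi$ in $X$. Sequences in two leaves which stay at bounded distance then have the same limit. The centre of $t\in T$ in $X_h$ is $c_h(t)=\sigma(h)c(\sigma(h)^{-1}t)$. We denote by $\rho_h(t,t')$ and $(t_1|t_3)^h_{t_2}$ the distances and Gromov products of these centres in $X_h$. Since $d$ is left-invariant,
\begin{equation}\label{EqUndist}
\rho_h(t,t')\asymp d(c_h(t),c_h(t'))
\end{equation}
with constants independent of $h$. This is the form in which we use that $\Lambda$ is undistorted.

\begin{lemma}\label{LemLeaves}
Let $V\subset H$ be compact. In {\rm(i)} and {\rm(iii)} the constants depend on $V$.
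\begin{enumerate}[(i)]
\item If $h'\in f(\gamma)hV$, then $\Lambda_{h'}$ and $\gamma\Lambda_h$ are at Hausdorff distance at most $C$, and
\[
d(c_{h'}(\gamma t),\gamma c_h(t))\leq C,\qquad(\gamma t_1|\gamma t_3)^{h'}_{\gamma t_2}\asymp(t_1|t_3)^h_{t_2}.
\]
\item For all $h,k\in H$, the Hausdorff distance between $\Lambda_{hk}$ and $\Lambda_h$ is $\preceq|k|$, and
\[
d(c_{hk}(t),c_h(t))\preceq|k|,\qquad(t_1|t_3)^{hk}_{t_2}\preceq(t_1|t_3)^h_{t_2}+|k|.
\]
\item If $h\in f(\gamma)V$, then $\av_N(\gamma t_1|\gamma t_3)^{ha}_{\gamma t_2}\asymp\av_N(t_1|t_3)^a_{t_2}$ for all $N\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The image of $\sigma(h')^{-1}\gamma\sigma(h)$ under $f$ lies in $WV^{-1}WE^4$. This element therefore lies in a power of $\Lambda$ which depends only on $V$, and we can apply \eqref{EqCentre}.

(ii) The first two bounds follow by applying (i) $|k|$ times with $\gamma=e$ and $V=W$. A nearest point projection from $\Lambda_h$ to $\Lambda_{hk}$ is thus a quasi-isometry with bounded multiplicative constant and with additive constant $\preceq|k|$. Apply Lemma \ref{LemMorse} to the image of the geodesic $[c_h(t_1),c_h(t_3)]$, with $\beta_0$ the image of a vertex closest to $c_h(t_2)$.

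(iii) Write $h=f(\gamma)k$, so that $ha=f(\gamma)(kak^{-1})k$. Now use (i) and the fact that $a\mapsto kak^{-1}$ is an orthogonal transformation of $A$.
\end{proof}

\section{Almost equivariant retractions}\label{SecRetractions}

The path metrics of two leaves at bounded Hausdorff distance agree only up to a multiplicative error. This is too coarse for defining circumcentres equivariantly. We begin by replacing them with lengths for which the multiplicative error is small.

\subsection{Measuring length by counting}

Fix a compact symmetric set $W_1\subset H$ containing $Wf(\Lambda)E$, so that $f(\Lambda_h)\subset hW_1$ for all $h$. For a small constant $\kappa>0$ and $t,t'\in T$ put
\[
\chi(t,t')=\max\{\vartheta(c(t),c(t'))-\kappa,\,0\},\qquad
m_h(t,t')=\sum_{q\in f^{-1}(hW_1)}\chi(q^{-1}t,q^{-1}t').
\]

\begin{lemma}\label{LemCount}
If $\kappa$ is small enough, then $m_h\asymp\rho_h$ and
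\[
m_h(t_1,t_2)+m_h(t_2,t_3)-m_h(t_1,t_3)\preceq(t_1|t_3)^h_{t_2}.
\]
\end{lemma}

\begin{proof}
The indices $q$ of the sum include $\Lambda_h$, and they lie in $\sigma(h)\Lambda^k$ for a fixed $k$. By \eqref{EqCentre},
\begin{equation}\label{EqVisual}
\big(c(q^{-1}t)\,\big|\,c(q^{-1}t')\big)\asymp d\big(q,[c_h(t),c_h(t')]\big).
\end{equation}
Hence only those $q$ contribute which are close to this geodesic of $X_h$, and each contributes a bounded amount. If $\rho_h(t,t')$ is large, then $c(q^{-1}t)\neq c(q^{-1}t')$, and for small $\kappa$ every vertex of the geodesic contributes at least $\kappa$. Thus $m_h\asymp\rho_h$.

Suppose next that $c_h(t_2)$ is at bounded distance from $[c_h(t_1),c_h(t_3)]$. We claim that the left-hand side of the asserted inequality is then bounded in absolute value. Only the points $q$ close to this geodesic matter. Suppose that $q$ is at distance $j$ from $c_h(t_2)$, on the side of $c_h(t_1)$, say. Then $\vartheta(c(q^{-1}t_2),c(q^{-1}t_3))\leq Ce^{-j/C}$ by \eqref{EqVisual}, and the contribution of $q$ is at most twice this number in absolute value. The claim follows by summation.

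In general, choose $s\in T$ such that $c_h(s)$ is close to all three sides of the triangle with vertices $c_h(t_i)$. Applying the claim to each side shows that the left-hand side is $2m_h(t_2,s)$ up to a bounded error, and $m_h(t_2,s)\preceq(t_1|t_3)^h_{t_2}$.
\end{proof}

We fix such a $\kappa$ and put $m_h^N=\av_Nm_{ha}$. By Lemma \ref{LemLeaves}(ii),
\begin{equation}\label{EqCrude}
m_h^N\preceq\rho_h+N\qquad\text{and}\qquad\rho_h\preceq m_h^N+N.
\end{equation}
No constant denoted by $C$ or implicit in $\preceq$ will depend on $N$.

\begin{lemma}\label{LemStable}
If $h'\in f(\gamma)hE^j$, then
\[
\big|m^N_{h'}(\gamma t,\gamma t')-m^N_h(t,t')\big|\leq C_j\Big(1+\frac{\rho_h(t,t')}{N}\Big).
\]
\end{lemma}

\begin{proof}
Put $\omega(k)=\av_N1_{W_1}(a^{-1}k)$. The two numbers to be compared are the sums of $\chi(q^{-1}t,q^{-1}t')$ over all $q\in\Gamma$, with weights $\omega(h'^{-1}f(\gamma q))$ and $\omega(h^{-1}f(q))$ respectively. We have $h'^{-1}f(\gamma q)=bh^{-1}f(q)$ for some $b\in E^{j+1}$, which depends on $q$. All the sets $B_N\triangle b^{-1}B_N$ lie in one spherical shell $\Omega\subset A$ of volume at most $C_j\operatorname{vol}(B_N)/N$. The two weights therefore differ by at most $\operatorname{vol}(B_N)^{-1}\int_\Omega1_{W_1}(a^{-1}h^{-1}f(q))\,da$. Summing over $q$, we bound the difference by
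\[
\frac1{\operatorname{vol}(B_N)}\int_\Omega m_{ha}(t,t')\,da\leq\frac{C_j}{N}\big(\rho_h(t,t')+N\big).\qedhere
\]
\end{proof}

\subsection{The defect}

The price of averaging is that $m_h^N$ need no longer be additive along geodesics up to a bounded error. To measure this, fix a large constant $R_0$. All that we require is that it exceeds a few constants determined by $X$, \eqref{EqCentre}, $t_0$ and $S_0$. We define the \emph{defect}
\[
D_N=1+\sup\big\{\av_N(t_1|t_3)^a_{t_2}\ :\ (t_1|t_3)_{t_2}\leq R_0\big\}.
\]
By Lemma \ref{LemLeaves}(ii) we have $D_N\preceq N$. We will see in Corollary \ref{CorDefect} that $D_N$ is in fact bounded for large $N$.

\begin{lemma}\label{LemMonotone}
If $(t_1|t_3)^h_{t_2}\leq R_0$, then
\[
m^N_h(t_1,t_3)\geq m^N_h(t_1,t_2)+C^{-1}\rho_h(t_2,t_3)-CD_N.
\]
\end{lemma}

\begin{proof}
Let $\bar\rho$ be the pseudo-metric $\av_N\rho_a$ on $T$. We first show that
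\begin{equation}\label{EqConcat}
\rho(t,t')\preceq\bar\rho(t,t')+D_N.
\end{equation}
By Lemma \ref{LemLeaves}(iii), elements of $\Lambda^2$ preserve $\bar\rho$ up to $\asymp$. Translating by $c(t)^{-1}$, we may thus assume that $|c(t)|\leq C$.

We concatenate translates of the pair $(t,t')$. Let $z_0=t$. Given $z_i\in T$, put $x_i=c(z_i)$, use Lemma \ref{LemTurn} to choose $s\in S_0$ with $(x_i^{-1}x_0|s\,c(t'))\leq C$, and let $z_{i+1}=x_ist'$. Then $(z_0|z_{i+1})_{z_i}\leq C$ and $\rho(z_i,z_{i+1})\asymp\rho(t,t')$, so that
\[
\rho(z_0,z_n)\geq n\big(C^{-1}\rho(t,t')-C\big).
\]
On the other hand $\rho(z_i,x_ist)\leq R_0$, and therefore
\[
\bar\rho(z_i,z_{i+1})\leq D_N+\bar\rho(x_ist,x_ist')\preceq D_N+\bar\rho(t,t').
\]
By Lemma \ref{LemLeaves}(ii) we have $\rho(z_0,z_n)\preceq\bar\rho(z_0,z_n)+N$. Dividing by $n$ and letting $n\to\infty$ gives \eqref{EqConcat}.

Now apply Lemma \ref{LemLeaves}(iii) with $\gamma=\sigma(h)$ to the triples $\sigma(h)^{-1}t_i$. It gives $\av_N(t_1|t_3)^{ha}_{t_2}\preceq D_N$. Together with \eqref{EqConcat} and $m_{ha}\asymp\rho_{ha}$ it also gives $\rho_h(t_2,t_3)\preceq m_h^N(t_2,t_3)+D_N$. It remains to average the inequality of Lemma \ref{LemCount} over the leaves $X_{ha}$.
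\end{proof}

\subsection{Weighted circumcentres}

If $\Phi:T\to\R$ is bounded below, we call $t_*\in T$ a \emph{minimizer} of $\Phi$ if $\Phi(t_*)\leq\inf\Phi+1$.

\begin{lemma}\label{LemCentre}
Let $\psi:T\to\R$, and assume that $\Phi(t)=\sup_{t'\in T}\big(m^N_h(t',t)-\psi(t')\big)$ is finite for all $t$. Then $\Phi$ is bounded below, and every minimizer $t_*$ satisfies
\[
\rho_h(t,t_*)\preceq\Phi(t)-\inf\Phi+D_N\qquad(t\in T).
\]
In particular, if $t'_*$ is a minimizer of another function $\Phi'$, and $|\Phi-\Phi'|\leq\eta$ at $t_*$ and at $t'_*$, then $\rho_h(t_*,t'_*)\preceq\eta+D_N$.
\end{lemma}

\begin{proof}
We have $\Phi\geq-\psi(t_0)$. Choose $s\in T$ such that $c_h(s)$ is close to the midpoint of $[c_h(t),c_h(t_*)]$. Since triangles are thin, each $t'\in T$ satisfies $(t'|t)^h_s\leq R_0$ or $(t'|t_*)^h_s\leq R_0$. Lemma \ref{LemMonotone} yields
\[
\inf\Phi\leq\Phi(s)\leq\max\{\Phi(t),\Phi(t_*)\}-C^{-1}\rho_h(t,t_*)+CD_N,
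\]
which is the first estimate. The second follows because $\Phi(t'_*)\leq\inf\Phi+2\eta+2$.
\end{proof}

A single application of this lemma would produce retractions which are equivariant up to an error of order $D_N$. We need an error which is much smaller than $D_N$. We achieve this by a second application, at a smaller scale $N_0$. In the next proposition the constants depend neither on $N$ nor on $N_0$.

\begin{proposition}\label{PropRetraction}
Let $N\geq N_0\geq1$ and put $R=N_0+D_N/N_0$. There are maps $p_h:\Gamma\to\Lambda_h$, depending measurably on $h\in H$, with the following properties.
\begin{enumerate}[(i)]
\item $d(p_h(x),p_h(y))\preceq d(x,y)+R$.
\item $d(p_h(x),x)\preceq d(x,\Lambda_h)+N$.
\item If $h'\in f(\gamma)hE^j$ and $d(x,\Lambda_h)\leq jN$, then $d(p_{h'}(\gamma x),\gamma p_h(x))\leq C_jR$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $h$ and $x$, and put
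\[
\ell(t)=d(x,c_h(t)),\qquad r=d(x,\Lambda_h)+N,\qquad w=D_N+N_0.
\]
Note that $w\preceq N$.

\emph{First minimization.} By \eqref{EqUndist} and \eqref{EqCrude} there is a constant $C_1$ with $m_h^N(t',t)\leq C_1(\ell(t')+\ell(t)+N)$. Define
\[
\Phi_{h,x}(t)=\sup_{t'\in T}\big(m^N_h(t',t)-2C_1\ell(t')\big).
\]
The term indexed by $t'$ is at most $C_1(\ell(t)+N-\ell(t'))$. A term with $\ell(t')\preceq r$ exists, and by \eqref{EqCrude} it is at least $C^{-1}\ell(t)-Cr$. Hence $\Phi_{h,x}$ is finite, and it has a minimizer $t_*$ with $\ell(t_*)\preceq r$. Moreover:
\begin{enumerate}[(a)]
\item If $\ell(t)\leq Lr$, then the supremum may be restricted to $\ell(t')\leq C_Lr$.
\end{enumerate}

\emph{Second minimization.} Put $\phi=\Phi_{h,x}(t_*)$. By Lemma \ref{LemCentre} and \eqref{EqCrude} there is a constant $C_2$ with
\[
\Phi_{h,x}(t')\geq\phi+C_2^{-1}\rho_h(t',t_*)-C_2w,\qquad m_h^{N_0}(t',t)\leq C_2(\rho_h(t',t)+N_0).
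\]
Let $K=2C_2^2$ and define
\[
\Psi_{h,x}(t)=\sup_{t'\in T}\big(m^{N_0}_h(t',t)-K\Phi_{h,x}(t')\big).
\]
The term indexed by $t'$ is at most $-K\phi+C_2\rho_h(t,t_*)-C_2\rho_h(t',t_*)+Cw$. The term indexed by $t_*$ is at least $-K\phi+C^{-1}\rho_h(t,t_*)-Cw$. Hence $\Psi_{h,x}$ is finite, and each of its minimizers $t^*$ satisfies $\rho_h(t^*,t_*)\preceq w$. Moreover:
\begin{enumerate}[(a)]
\setcounter{enumi}{1}
\item If $\rho_h(t,t_*)\leq Lw$, then the supremum may be restricted to $\rho_h(t',t_*)\leq C_Lw$.
\end{enumerate}
We take for $t^*$ the first minimizer in a fixed enumeration of $T$, and put $p_h(x)=c_h(t^*)$. This depends measurably on $h$, and (ii) holds.

To prove (i), note that $|\Phi_{h,x}-\Phi_{h,y}|\leq2C_1d(x,y)$ everywhere. It follows that $|\Psi_{h,x}-\Psi_{h,y}|\leq2C_1Kd(x,y)$. Now apply Lemma \ref{LemCentre} at scale $N_0$, and recall that $D_{N_0}\preceq N_0$.

To prove (iii), we compare $\Phi=\Phi_{h,x}$ and $\Psi=\Psi_{h,x}$ with
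\[
\Phi'(t)=\Phi_{h',\gamma x}(\gamma t)\qquad\text{and}\qquad\Psi'(t)=\Psi_{h',\gamma x}(\gamma t).
\]
Let $t'_*$ and $t'^*$ be the minimizers of $\Phi'$ and $\Psi'$ which correspond to the ones chosen for $(h',\gamma x)$. All constants may now depend on $j$. By Lemma \ref{LemLeaves}(i), the distance $d(\gamma x,c_{h'}(\gamma t))$ differs from $\ell(t)$ by a bounded amount, and $\rho_{h'}(\gamma t,\gamma t')\asymp\rho_h(t,t')$. Also $r\preceq N$. Thus (a) and Lemma \ref{LemStable} show that
\[
|\Phi(t)-\Phi'(t)|\leq C_L\qquad\text{whenever }\ell(t)\leq LN.
\]
By Lemma \ref{LemCentre} we get $\rho_h(t_*,t'_*)\preceq w$. Hence $t^*$ and $t'^*$ both lie within $Cw$ of $t_*$. By (b), the suprema defining $\Psi$ and $\Psi'$ at these two points only involve triples within $Cw$ of $t_*$, and for these $\ell\preceq N$. Lemma \ref{LemStable} at scale $N_0$ now gives
\[
|\Psi-\Psi'|\preceq w/N_0\qquad\text{at }t^*\text{ and at }t'^*.
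\]
A final application of Lemma \ref{LemCentre}, at scale $N_0$, yields $\rho_h(t^*,t'^*)\preceq w/N_0+N_0\preceq R$.
\end{proof}

\section{Random leaves}\label{SecRandom}

\subsection{Going to a random leaf and back}\label{SecBack}

In this subsection we fix $N\geq N_0$, the corresponding $R$ and $p_h$, and an element $h\in H$ with $|h|\leq C_*N$. Let $U\subset H$ be a compact set of positive measure. We write $\bP$ and $\bE$ for probability and expectation when $u$ is uniformly distributed in $U$. Constants may depend on $U$, but not on $N$, $N_0$ or $h$. Put
\[
v_h(u)=p_u(p_{uh}(e))\in\Lambda_u.
\]
Suppose that $u$ and $f(x)$ range over fixed compact sets. By Lemma \ref{LemLeaves}(ii) we can apply Proposition \ref{PropRetraction}(iii) twice with $\gamma=x$. Together with Proposition \ref{PropRetraction}(i) this gives
\begin{equation}\label{EqBack}
d\big(p_up_{uh}(x),\,x\,v_h(f(x)^{-1}u)\big)\preceq R,\qquad
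d\big(v_h(u),\,x\,v_h(f(x)^{-1}u)\big)\preceq|x|+R.
\end{equation}

\begin{lemma}\label{LemTail}
We have $\bP(|v_h(u)|\geq s)\leq Ce^{-s/(CR)}$ for all $s\geq0$.
\end{lemma}

\begin{proof}
Put $\phi_U(s)=\nu\{u\in U:|v_h(u)|\geq s\}$. Choose a finite set $S_U\subset\Gamma$ with $U\subset f(S_U)W$. By \eqref{EqBack} and left-invariance of $\nu$,
\begin{equation}\label{EqWindow}
\phi_U(s+C_UR)\leq|S_U|\,\phi_W(s).
\end{equation}
It thus suffices to prove the lemma for $W$.

Take $U=\overline{f(\Lambda^3)}\,W$ and $M=2|S_U|+1$, and let $\lambda_1,\dots,\lambda_M$ be as in Lemma \ref{LemSchottky}. Let $Q_i$ be the set of those $u\in W$ for which $|v_h(u)|\geq s$ and $i$ is admissible for $\pi(v_h(u))$. Then $\sum_i\nu(Q_i)\geq(M-1)\phi_W(s)$. By \eqref{EqBack},
\[
d\big(v_h(f(\lambda_i)u),\lambda_iv_h(u)\big)\preceq R\qquad(u\in W).
\]
If $u\in Q_i$ and $u'\in Q_j$ with $i\neq j$, then $\lambda_iv_h(u)$ and $\lambda_jv_h(u')$ have bounded Gromov product and length at least $s-C$. They are therefore at distance at least $C^{-1}s-C$. It follows that the sets $f(\lambda_i)Q_i\subset U$ are pairwise disjoint as soon as $s\geq CR$, and on each of them $|v_h|\geq s-CR$. Thus
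\[
(M-1)\phi_W(s)\leq\phi_U(s-CR).
\]
By \eqref{EqWindow} we obtain $\phi_W(s)\leq\frac12\phi_W(s-CR)$ for all $s\geq CR$, and the lemma follows.
\end{proof}

\begin{proposition}\label{PropRandom}
Let $x\in\Lambda$ and $t\in T$, and let $t_1,t_2,t_3\in T$ satisfy $(t_1|t_3)_{t_2}\leq R_0$. Then
\[
\bE\,d(x,p_up_{uh}(x))\preceq R,\qquad
\bE\,d\big(p_{uh}(c(t)),c_{uh}(t)\big)\preceq R,\qquad
\bE\,(t_1|t_3)^{uh}_{t_2}\preceq R.
\]
\end{proposition}

\begin{proof}
Put $\Delta_u(x)=d(x,p_up_{uh}(x))$. By \eqref{EqBack} we have $\Delta_u(x)\leq|v_h(f(x)^{-1}u)|+CR$. Lemma \ref{LemTail}, applied to the compact set $\overline{f(\Lambda)}{}^{-1}U$, gives
\begin{equation}\label{EqTail}
\bP(\Delta_u(x)\geq s)\leq Ce^{-s/(CR)}\qquad(x\in\Lambda).
\end{equation}
This proves the first estimate.

Let $(\alpha_i)$ be a finite or infinite geodesic in $X$, with $0$ among its indices. Choose $C_3$ such that $d_X\leq C_3d$ on $\Lambda$, and put
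\[
\Xi=\sup_i\Big(\Delta_u(\alpha_i)-\frac{|i|}{2C_3}\Big).
\]
By Proposition \ref{PropRetraction}(i), the number $\Delta_u(\alpha_i)$ changes by at most $CR$ when $i$ changes by at most $\lceil R\rceil$. A union bound over the multiples of $\lceil R\rceil$ and \eqref{EqTail} therefore give
\[
\bP(\Xi\geq s+CR)\leq\sum_{n\geq0}Ce^{-(s+nR/(2C_3))/(CR)}\leq Ce^{-s/(CR)}.
\]
In particular $\bE\,\Xi\preceq R$.

The points $\beta_i=p_{uh}(\alpha_i)$ of $X_{uh}$ satisfy $d(\beta_i,\beta_j)\preceq|i-j|+R$. For $i\leq0\leq j$ we also have
\[
\frac{j-i}{C_3}\leq d(\alpha_i,\alpha_j)\leq2\Xi+\frac{j-i}{2C_3}+C\big(d(\beta_i,\beta_j)+R\big).
\]
By Lemma \ref{LemMorse}, the point $\beta_0$ is within $C(\Xi+R)$ of the geodesic of $X_{uh}$ which joins the endpoints of $(\beta_i)$. By Proposition \ref{PropRetraction}(ii), the endpoints at infinity of $(\beta_i)$ and of $(\alpha_i)$ agree.

Apply this to the three sides of the ideal triangle $t$, with $\alpha_0$ close to $c(t)$. We find that the expected distance from $p_{uh}(c(t))$ to each side of $t$ in $X_{uh}$ is $\preceq R$. In a hyperbolic space, a point within distance $D$ of all three sides of a triangle is within $CD+C$ of its centre. This proves the second estimate. For the third, apply the same argument to $[c(t_1),c(t_3)]$, with $\alpha_0$ close to $c(t_2)$. Then use the second estimate to replace each $p_{uh}(c(t_i))$ by $c_{uh}(t_i)$.
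\end{proof}

\subsection{Bounding the defect}

\begin{corollary}\label{CorDefect}
There is $N_0$ such that $D_N$ is bounded over all $N\geq N_0$.
\end{corollary}

\begin{proof}
Take $U=W$, and let $(t_1|t_3)_{t_2}\leq R_0$. By Lemma \ref{LemLeaves}(iii) with $\gamma=e$, and by Proposition \ref{PropRandom} with $h=a\in B_N$,
\[
\av_N(t_1|t_3)^a_{t_2}\preceq\av_N\bE\,(t_1|t_3)^{ua}_{t_2}\preceq R.
\]
Hence $D_N\leq C_4(N_0+D_N/N_0)$, where $C_4\geq 1$ is independent of $N$ and $N_0$. Since $D_N$ is finite, the choice $N_0=2C_4$ gives $D_N\leq4C_4^2$.
\end{proof}

From now on we fix this $N_0$, so that $R$ is bounded. When an element $h\in H$ is given, we use the retractions constructed with $N=\max\{N_0,|h|\}$. These are the same for $h$ and $h^{-1}$. The estimates of Subsection \ref{SecBack} then hold for all $h\in H$, with $R$ replaced by a constant.

\begin{corollary}\label{CorCompare}
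For every $L$ there is $L'$ such that the following holds for all $h_0,h\in H$ and $t,t'\in T$, where $u$ is uniformly distributed in $W$.
\begin{enumerate}[(i)]
\item If $\rho_{h_0}(t,t')\leq L$, then $\bP\big(\rho_{h_0uh}(t,t')\leq L'\big)\geq2/3$.
\item If $\rho_{h_0}(t,t')\geq L'$, then $\bP\big(\rho_{h_0uh}(t,t')\leq L\big)\leq1/3$.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $h_0=f(\sigma(h_0))k$ with $k\in W$, and translate by $\sigma(h_0)^{-1}$. By Lemma \ref{LemLeaves}(i) it suffices to compare $\rho$ with $\rho_{kuh}$. Here $ku$ is uniformly distributed in the subset $kW$ of $W^2$, whose measure does not depend on $k$. We therefore take $U=W^2$ in Proposition \ref{PropRandom}. Let $\Theta$ be the sum of the first two random variables of that proposition, taken for $(c(t),t)$ and for $(c(t'),t')$. Then $\bE\,\Theta\leq C$. Since $p_{uh}$ and $p_u$ are coarsely Lipschitz,
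\[
\rho_{uh}(t,t')\preceq\rho(t,t')+\Theta\qquad\text{and}\qquad\rho(t,t')\preceq\rho_{uh}(t,t')+\Theta.
\]
Now apply Markov's inequality.
\end{proof}

\subsection{Seeing the whole boundary of a random leaf}

Corollary \ref{CorCompare} concerns triples which are fixed before the leaf is chosen. We now show that finitely many such triples suffice to approximate any prescribed configuration in the random leaf. Put
\[
g_h(u)=p_{uh}(e),\qquad\tau_h(u)=f(g_h(u))^{-1}uh.
\]
Since $g_h(u)\in\Lambda_{uh}$, we have $\tau_h(u)\in W_1$.

\begin{lemma}\label{LemTransport}
For every compact set $U\subset H$ and every $\eta>0$ there is $\eta'>0$ such that $\nu(U\cap\tau_h^{-1}(B))<\eta$ for all $h\in H$ and all Borel sets $B$ with $\nu(B)<\eta'$.
\end{lemma}

\begin{proof}
Let $U_M=\{u\in U:|v_h(u)|\leq M\}$. By Lemma \ref{LemTail}, $\nu(U\setminus U_M)\to0$ as $M\to\infty$, uniformly in $h$. Let $u\in U_M$ and $g=g_h(u)$. Then $v_h(u)=p_u(g)$ and $f(g)^{-1}u=\tau_h(u)h^{-1}$. Proposition \ref{PropRetraction}(iii) with $\gamma=g^{-1}$ gives
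\[
d\big(g^{-1},p_{\tau_h(u)h^{-1}}(e)\big)\leq d(g^{-1},g^{-1}v_h(u))+C\leq M+C.
\]
Thus $\tau_h(u)$ determines $g$, and hence $u$, up to at most $C_M$ possibilities. On each of the countably many sets where $g_h$ is constant, $\tau_h$ is a left translation followed by right translation by $h$. It therefore multiplies $\nu$ by the value $\Delta_H(h)$ of the modular function. We conclude that
\[
\Delta_H(h)\,\nu(U_M\cap\tau_h^{-1}(B))\leq C_M\,\nu(B).
\]
Taking $U=W$, $B=W_1$ and $M$ large, we see that the homomorphism $\Delta_H$ is bounded, and hence trivial. The lemma now follows from the same inequality.
\end{proof}

\begin{proposition}\label{PropDense}
For every $\eta>0$ there is a finite set $Z_1\subset Z_0$ with the following property. If $h\in H$ and $u$ is uniformly distributed in $W$, then with probability at least $1/2$ the set $g_h(u)^{-1}Z_1$ is $\eta$-dense in $(Z,\vartheta)$.
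\end{proposition}

\begin{proof}
Let $\lambda\in\Lambda$ and $g=g_h(u)$. We look for a point $x\in\Gamma$ whose triple $xt_0$ has its centre in $X_{uh}$ close to $g\lambda$. Put
\[
u_1=f(\lambda)^{-1}\tau_h(u),\qquad g'=g_{h^{-1}}(u_1),\qquad u_2=\tau_{h^{-1}}(u_1),\qquad x=g\lambda g'.
\]
Then $uh\in f(g\lambda)u_1E$ and $u\in f(x)u_2E^2$. Proposition \ref{PropRetraction}(iii) and Lemma \ref{LemLeaves}(i) show that each of the following four pairs of points is at bounded distance:
\begin{align*}
&x\ \text{ and }\ p_u(g\lambda); &&p_{uh}(x)\ \text{ and }\ g\lambda\,v_{h^{-1}}(u_1);\\
&p_{uh}(x)\ \text{ and }\ x\,p_{u_2h}(e); &&c_{uh}(xt_0)\ \text{ and }\ x\,c_{u_2h}(t_0).
\end{align*}
Moreover $p_u(g)=v_h(u)$, and $c(g^{-1}xt_0)$ is at bounded distance from $g^{-1}c_{uh}(xt_0)$. Therefore
\begin{align*}
|x|&\preceq|v_h(u)|+|\lambda|,\\
d(\lambda,c(g^{-1}xt_0))&\preceq|v_{h^{-1}}(u_1)|+d(p_{u_2h}(e),c_{u_2h}(t_0)).
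\end{align*}
The random points $u_1$ and $u_2$ lie in a fixed compact set. By Lemma \ref{LemTransport}, applied once and twice respectively, their laws are absolutely continuous with respect to $\nu$, uniformly in $h$ and $\lambda$. Lemma \ref{LemTail} and Proposition \ref{PropRandom} thus give the following. For every $\eta'>0$ there is $M$, independent of $h$ and $\lambda$, such that with probability at least $1-\eta'$ we have
\begin{equation}\label{EqFound}
|x|\leq M(1+|\lambda|)\qquad\text{and}\qquad d(\lambda,c(g^{-1}xt_0))\leq M.
\end{equation}

Choose an $\eta/2$-dense set $\{\xi_1,\dots,\xi_J\}\subset Z$, and let $M$ correspond to $\eta'=1/(2J)$. Choose $\lambda_j\in\Lambda$ so far out on a ray from $e$ to $\xi_j$ that every triple whose centre is within $M$ of $\lambda_j$ has a point within $\eta/2$ of $\xi_j$. Let $Z_1$ consist of the points of all triples $xt_0$ with $|x|\leq M(1+\max_j|\lambda_j|)$. With probability at least $1/2$, \eqref{EqFound} holds for all the $\lambda_j$ at once, and then $g^{-1}Z_1$ is $\eta$-dense.
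\end{proof}

\section{Uniformity and its consequences}\label{SecFinal}

\subsection{The uniformity theorem}\label{SecUniform}

The idea of the last step is as follows. If uniformity fails, then along a random walk on $H$ one of finitely many pairs of triples is, half of the time, close in the current leaf and far apart in a neighbouring one. By Corollary \ref{CorCompare} the remote future of the walk remembers which of the two leaves was entered. A bounded martingale cannot acquire that much information.

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Every vertex of $X$ is close to the centre of a triple, so any two triples $t,t'$ are joined by a chain of at most $\rho(t,t')+2$ steps of $\rho$-length at most $R_0$. It therefore suffices to bound $\rho(\gamma^{-1}t,\gamma^{-1}t')$ over all $\gamma\in\Gamma$ and all $t,t'$ with $\rho(t,t')\leq R_0$. Suppose that there is no such bound.

\emph{Step 1: critical leaves.} Let $L$ be large, to be chosen below, and choose $\gamma,t,t'$ with $\rho(t,t')\leq R_0$ and $\rho(\gamma^{-1}t,\gamma^{-1}t')\geq L$. Choose $\eta>0$ so small that any triples whose coordinates are $\eta$-close to those of $t$ and $t'$ consist of distinct points, and satisfy the same two inequalities up to an additive constant $C$. Let $Z_1$ be given by Proposition \ref{PropDense}, and let $T_1\subset T$ be the finite set of triples of distinct points of $Z_1$. Choose a finite set $\mathcal K\subset H$ with $e\in\mathcal K$ and $W_1f(\gamma)E\subset\mathcal KW$.

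Let $h\in H$, let $u\in W$, and suppose that $g^{-1}Z_1$ is $\eta$-dense for $g=g_h(u)$. Then there are $s,s'\in T_1$ with
\[
\rho(g^{-1}s,g^{-1}s')\leq R_0+C,\qquad\rho((g\gamma)^{-1}s,(g\gamma)^{-1}s')\geq L-C.
\]
We have $uh\in f(g)W_1$, and $uhk\in f(g\gamma)W$ for some $k\in\mathcal K$. By Lemma \ref{LemLeaves}(i),
\[
\rho_{uh}(s,s')\leq L_1\qquad\text{and}\qquad\rho_{uhk}(s,s')\geq C^{-1}L-C,
\]
where $L_1$ and $C$ do not depend on $L$, $\gamma$, $t$ or $t'$. In the notation of Corollary \ref{CorCompare}, put $L_2=L_1'$ and $L_3=L_2'$. We now fix $L$ so large that $C^{-1}L-C\geq L_3$.

Call $h'\in H$ \emph{critical} for $(s,s')$ if $\rho_{h'}(s,s')\leq L_1$ and $\rho_{h'k}(s,s')\geq L_3$ for some $k\in\mathcal K$. We have shown that for every $h$, with probability at least $1/2$, the element $uh$ is critical for some pair in $T_1\times T_1$.

\emph{Step 2: a martingale.} Let $u_0,u_1,\dots$ be uniformly distributed in $W$ and let $k_1,k_2,\dots$ be uniformly distributed in $\mathcal K$, all independent. Put
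\[
h_n=u_0k_1u_1\cdots k_nu_n.
\]
Since $u_0^{-1}h_n$ is independent of $u_0$, Step 1 shows that each $h_n$ is critical for some pair with probability at least $1/2$.

Fix $J\in\mathbb N$ and a pair $(s,s')$, and consider the event $\mathcal A=\{\rho_{h_J}(s,s')\leq L_2\}$. Let $\mathcal F_n$ be the $\sigma$-algebra generated by $u_0,k_1,\dots,k_n,u_n$. The random variables
\[
\delta_n=\bP(\mathcal A\mid\mathcal F_n,k_{n+1})-\bP(\mathcal A\mid\mathcal F_n)\qquad(0\leq n<J)
\]
are among the increments of a martingale with values in $[0,1]$. Hence $\sum_n\bE\,\delta_n^2\leq1$.

Suppose that $h_n$ is critical for $(s,s')$, and let $k\in\mathcal K$ be as in the definition. We have $h_J=(h_nk_{n+1})\,u_{n+1}\,h$, where $h$ is independent of $\mathcal F_n$, $k_{n+1}$ and $u_{n+1}$. By Corollary \ref{CorCompare}, the probability $\bP(\mathcal A\mid\mathcal F_n,k_{n+1})$ is at least $2/3$ if $k_{n+1}=e$, and at most $1/3$ if $k_{n+1}=k$. For one of these two values we have $|\delta_n|\geq1/6$, and thus
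\[
\bE(\delta_n^2\mid\mathcal F_n)\geq\frac1{36|\mathcal K|}.
\]
It follows that the expected number of $n<J$ for which $h_n$ is critical for $(s,s')$ is at most $36|\mathcal K|$. Summing over all pairs, we obtain $J/2\leq36|\mathcal K||T_1|^2$. This is absurd for large $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmUniform}]
For $\gamma\in\Gamma$ and $x\in\Lambda$ put $\gamma\cdot x=c(\gamma xt_0)$. By Theorem \ref{ThmMain} and \eqref{EqCentre} these maps are coarsely Lipschitz with common constants. The triples $(\gamma'\cdot x)t_0$ and $\gamma'xt_0$ are at bounded $\rho$-distance, so Theorem \ref{ThmMain} also shows that $\gamma\cdot(\gamma'\cdot x)$ is uniformly close to $(\gamma\gamma')\cdot x$. Finally, $d(\gamma\cdot x,\gamma x)\leq C_k$ for $\gamma\in\Lambda^k$, again by \eqref{EqCentre}. In particular $e\cdot x$ is uniformly close to $x$, so the maps are quasi-isometries with common constants.
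\end{proof}

\subsection{Envelopes}\label{SecEnvelopes}

Two quasi-actions are \emph{quasi-conjugate} if there is a quasi-isometry between the two spaces which is equivariant up to a uniformly bounded error. A quasi-action is \emph{cobounded} if its quasi-orbits are coarsely dense.

\begin{lemma}\label{LemGeometric}
Let $(\Lambda,\Gamma)$ be a finitely generated approximate group, let $Y$ be a proper metric space with a base point $o$, and let $\varphi:\Gamma\to\Is(Y)$ be a homomorphism. If the orbit map $\gamma\mapsto\varphi(\gamma)o$ restricts to a quasi-isometry $\Lambda\to Y$, then $\varphi$ is a geometric representation.
\end{lemma}

\begin{proof}
The orbit map is Lipschitz on $\Gamma$, and $\Lambda^3$ lies in a bounded neighbourhood of $\Lambda$. Hence it is also a quasi-isometry on $\Lambda^3$. Since $\Is(Y)$ acts properly on $Y$, the set $\varphi(\Lambda)^3$ is locally finite and $\varphi(\Lambda)$ is relatively dense in $\Is(Y)$. By \cite[Prop.~2.9]{BH}, $\varphi(\Lambda)$ is a uniform approximate lattice. The maps $\Lambda\to\varphi(\Lambda)\to Y$ are both Lipschitz, where $\varphi(\Lambda)$ carries a word metric of $\varphi(\Gamma)$, and their composition is a quasi-isometry. Hence the first map is a quasi-isometry.
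\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmEnvelope}]
The quasi-action of Theorem \ref{ThmUniform} is cobounded, and by Lemma \ref{LemTurn} it fixes no boundary point. Margolis \cite[Cor.~G]{Mar1} proved that every cobounded quasi-action on a proper non-elementary hyperbolic space without a fixed boundary point is quasi-conjugate to an isometric action on a space $Y$, which is either a rank one symmetric space of non-compact type or a connected locally finite graph. Since $\lambda\cdot e$ is uniformly close to $\lambda$ for $\lambda\in\Lambda$, the orbit map $\Lambda\to Y$ is at bounded distance from the quasi-conjugacy. Now apply Lemma \ref{LemGeometric}.
\end{proof}

\subsection{Symmetric spaces and trees}\label{SecQI}

\begin{proof}[Proof of Theorem \ref{ThmQI}]
Part (ii) is proved in the same way as Theorem \ref{ThmEnvelope}. One uses the theorem of Mosher, Sageev and Whyte \cite[Thm.~1]{MSW}, by which a cobounded quasi-action on a bushy tree of bounded valence is quasi-conjugate to an isometric action on such a tree.

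For (i), let $Y=Y_1\times\dots\times Y_n$ be the de Rham decomposition. We use the following theorems of Kleiner and Leeb.
\begin{enumerate}[(a)]
\item Every $(K,D)$-quasi-isometry of $Y$ is, at a distance bounded in terms of $K$ and $D$, a product of quasi-isometries between the factors, possibly permuting them \cite[Thm.~1.1.2]{KL}.
\item Every $(K,D)$-quasi-isometry of a factor of rank at least two is, at a distance bounded in terms of $K$ and $D$, a unique isometry \cite[Thm.~1.1.3]{KL}.
\item Every cobounded quasi-action on $Y$ is quasi-conjugate to an isometric action, after rescaling the metrics of the factors \cite[Thm.~1.5]{KL2}.
\end{enumerate}
Parts (a) and (b), and the Morse lemma in the factors of rank one, imply:
\begin{enumerate}[(a)]
\setcounter{enumi}{3}
\item Two $(K,D)$-quasi-isometries of $Y$ at finite distance are at a distance bounded in terms of $K$ and $D$.
\end{enumerate}

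Let $(\Lambda,\Gamma)$ be a finitely generated approximate group, and let $\psi:\Lambda\to Y$ be a quasi-isometry. Conjugating the left-regular quasi-action by $\psi$, we obtain quasi-isometries $\phi_\gamma$ of $Y$ whose constants are uniform over each $\Lambda^k$. We claim that all $\phi_\gamma$, $\gamma\in\Gamma$, are at finite distance from quasi-isometries with common constants. It suffices to show this for a subgroup $\Gamma_0$ of finite index. By (a), after passing to $(\Lambda^k\cap\Gamma_0,\Gamma_0)$ for some large $k$, we may assume that no factors are permuted. We can then treat each factor separately. For a factor of higher rank the claim is (b).

Let $Y_i$ have rank one. Write $Y=Y_i\times Y'$ and $\psi(e)=(o_i,o')$. For large $r$ the set
\[
\Lambda_i=\psi^{-1}\big(Y_i\times B_r(o')\big)\subset\Lambda
\]
is quasi-isometric to $Y_i$. By (a), for $\gamma\in\Lambda^k$ the map $\phi_\gamma$ sends $Y_i\times\{o'\}$ to within bounded Hausdorff distance of the parallel slice through $\phi_\gamma(\psi(e))$, with a bound depending only on $k$. Hence $\gamma\Lambda_i$ is at finite Hausdorff distance from $\Lambda_i$ for every $\gamma\in\Gamma$, and this distance is bounded over $\gamma\in\Lambda_i$. By left-invariance of $d$ it is also bounded over $\gamma\in\Lambda_i^{-1}$.

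Let $S$ be a finite symmetric generating set of $\Gamma$, and put $\Lambda_i'=\Lambda_i\cup\Lambda_i^{-1}\cup S$. By the previous paragraph, $\Lambda_i'$ and $(\Lambda_i')^2$ lie in a bounded neighbourhood of $\Lambda_i$, that is, in finitely many translates of $\Lambda_i$. Thus $(\Lambda_i',\Gamma)$ is an approximate group quasi-isometric to $Y_i$. Under its left-regular quasi-action, $\gamma$ acts at finite distance from the $i$-th component of $\phi_\gamma$. Theorem \ref{ThmUniform} now proves the claim for $Y_i$.

Return to the original group $\Gamma$. By (d), the maps provided by the claim form a quasi-action of $\Gamma$ on $Y$, and for $\gamma\in\Lambda$ they are uniformly close to $\phi_\gamma$. This quasi-action is cobounded, so (c) applies. The isometry group of any rescaled metric is contained in the isometry group of the Killing metric. We thus obtain a homomorphism $\Gamma\to\Is(Y)$ whose orbit map is a quasi-isometry on $\Lambda$, and Lemma \ref{LemGeometric} finishes the proof.
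\end{proof}

\subsection{Commensurated subgroups}\label{SecComm}

\begin{proof}[Proof of Corollary \ref{CorComm}]
Assume (i), and let $S$ be a finite symmetric generating set of $\Gamma$. Since $\Sigma$ is commensurated, each coset $s\Sigma$ is covered by finitely many cosets $\Sigma\gamma$. Hence $(\Sigma\cup S,\Gamma)$ is an approximate group, and by (i) it is undistorted hyperbolic. The proof of Theorem \ref{ThmEnvelope} gives an isometric action of $\Gamma$ on a space $Y$ of the required kind whose orbit map is a quasi-isometry on $\Sigma$. This proves (ii).

Conversely, assume (ii). Then the orbit map is Lipschitz on $\Gamma$, and it is a quasi-isometry on $\Sigma$ for a word metric of $\Sigma$. Hence $\Sigma$ is undistorted.

Finally, the coset graph of $\Gamma/\Sigma$ is connected and locally finite. The group $\Gamma$ acts transitively on its vertices, with stabilizer $\Sigma$. Since $\Sigma$ acts properly and cocompactly on $Y$, the diagonal action of $\Gamma$ on the product is proper and cocompact.
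\end{proof}

Our results say nothing about Euclidean factors, and by Example \ref{ExFibre} they do not extend as stated to distorted approximate groups. We close with a question in a different direction.

\begin{problem}
Does Theorem \ref{ThmUniform} hold for every finitely generated approximate group which is quasi-isometric to a proper geodesic space with at least three points in its Morse boundary?
\end{problem}

\end{document}
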